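\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Pf}{{\bf Proof. }}
\newcommand{\bl}{\blacksquare}

\begin{document}

\title[Direct sums of $\ell_p$ spaces]{Uniform and Coarse Classification of Direct Sums of $\ell_p$ Spaces, $0<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite direct sums of the spaces $\ell_p$, $0<p<\infty$, up to uniform homeomorphism and up to coarse equivalence. Two such sums are equivalent in either sense if and only if they have the same exponents, with one exception: the exponent $1$ can be added or removed whenever some exponent is less than $1$. In particular, for $0<p<1$ the space $\ell_p\oplus\ell_q$ is uniformly homeomorphic to $\ell_p$ if and only if $q=p$ or $q=1$. We also determine which of these sums are uniform or coarse retracts of one another.
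\end{abstract}

\maketitle

\section{\bf Introduction}

The {\it modulus of continuity} of a map $f$ between quasi-Banach spaces is the function
$$
\omega_f(t)=\sup\{\|f(x)-f(y)\|:~\|x-y\|\le t\},\quad t>0.
$$
The map is {\it uniformly continuous} if $\omega_f(t)\to0$ as $t\to0$, and it is {\it coarse} if $\omega_f(t)<\infty$ for all $t$. By subdividing segments, one sees that uniformly continuous maps are coarse. A {\it uniform homeomorphism} is a uniformly continuous bijection with uniformly continuous inverse.

A space $Z$ is a {\it coarse retract} of a space $E$ if there are coarse maps $f:Z\to E$ and $g:E\to Z$ such that
$$
\sup_{z\in Z}\|g(f(z))-z\|<\infty.
$$
If $f\circ g$ is also at a bounded distance from the identity, the two spaces are {\it coarsely equivalent}. We call $Z$ a {\it uniform retract} of $E$ if $f$ and $g$ can be chosen uniformly continuous with $g\circ f$ equal to the identity.

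With a finite nonempty set $P\subset(0,\infty)$ we associate the space
$$
\ell_P=\bigoplus_{p\in P}\ell_p.
$$
The subject of this paper is the question of how much of the set $P$ can be recovered from the uniform or the coarse structure of $\ell_P$.

For Banach spaces the answer is known. Lindenstrauss [L] and Enflo [E] distinguished the individual spaces $\ell_p$, $p\ge1$. Johnson, Lindenstrauss and Schechtman [JLS] proved that $\ell_p$, $1<p<\infty$, is determined by its uniform structure, and that so is $\ell_p\oplus\ell_q$ if $p,q\in(1,2)$ or $p,q\in(2,\infty)$. Kalton and Randrianarivony [KR] treated exponents on both sides of $2$. Their results imply that the spaces $\ell_P$, $P\subset[1,\infty)$, are pairwise coarsely inequivalent. See [BL] for the general theory.

Much less is known when exponents below $1$ are allowed. Weston [W] showed that $L_p[0,1]$ and $\ell_q$ are not uniformly homeomorphic for $p,q\le1$. Lipschitz embeddings between the classical spaces with $p<1$ were studied by Albiac [A] and by Albiac and Baudier [AB], and Lipschitz isomorphisms of quasi-Banach spaces by Albiac and Kalton [AK]. As far as we know, the classification of the sums $\ell_P$ has remained open in this range. The method of [KR] cannot decide it: that method rules out coarse Lipschitz embeddings, whereas the spaces $\ell_p$, $0<p\le1$, with their natural large scale metrics all embed in one another (see the remark at the end of \S 6).

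We solve the problem for arbitrary exponents. Put
$$
P^*\df\left\{\begin{array}{ll}P\cup\{1\},&\min P<1,\\P,&\min P\ge1.\end{array}\right.
$$
We prove that {\it $\ell_P$ and $\ell_Q$ are uniformly homeomorphic if and only if they are coarsely equivalent, and that this happens if and only if $P^*=Q^*$}. Thus $\ell_{1/2}$ is uniformly homeomorphic to $\ell_{1/2}\oplus\ell_1$, but not to $\ell_{1/2}\oplus\ell_q$ for any $q$ strictly between $1/2$ and $1$.

The necessary background is given in \S 2. In \S 3 we construct a uniform homeomorphism of $\ell_p\oplus\ell_1$ onto $\ell_p$ for $p<1$. In \S 4 we prove three results on maps of cubes of high dimension. They are used in \S 5 to show that every exponent $q<1$ is a coarse invariant, even when both smaller and larger exponents are present. This is the main step. The classification is completed in \S 6. We do not address the question of whether the function spaces $L_p[0,1]$, $0<p\le1$, are uniformly homeomorphic to one another.

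\section{\bf Preliminaries}

{\bf Quasi-Banach spaces.} We refer to [KPR] for the basic facts. All spaces are real. This is no restriction, since the complex space $\ell_p$ is isomorphic over $\R$ to the real one. A space is {\it $r$-normed}, $0<r\le1$, if $\|x+y\|^r\le\|x\|^r+\|y\|^r$. It is then also $s$-normed for every $s<r$. Finite direct sums carry the maximum quasi-norm. For $p<1$ the space $\ell_p$ is $p$-normed, and
$$
d_p(x,y)\df\sum_j|x_j-y_j|^p
$$
is a metric on it.

{\bf Word length.} For a vector $x$ in a quasi-Banach space, let $\lambda(x)$ be the least integer $k\ge0$ such that $x$ is a sum of $k$ vectors of the closed unit ball. The function $\lambda$ is subadditive, and $\lambda(tx)\le\lambda(x)$ for $|t|\le1$. In a Banach space $\lambda(x)=\lceil\|x\|\rceil$. In a finite direct sum $\lambda$ is the maximum of the lengths of the components. If $f$ is a coarse map, then
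\begin{equation}
\label{2.1}
\lambda(f(x)-f(y))\le\lceil\omega_f(1)\rceil\,\lambda(x-y).
\end{equation}

In an $r$-normed space we have
\begin{equation}
\label{2.2}
\lambda(x/L)\le2L^{-r}\lambda(x)+1,\quad L\ge1.
\end{equation}
To see this, divide the summands of $x$ into groups of at most $\lfloor L^r\rfloor$ terms and note that $\lfloor L^r\rfloor\ge L^r/2$.

A sequence of numbers in $[0,1]$ with sum $S$ can be divided into at most $2S+1$ groups, each with sum at most $1$. Indeed, start a new group whenever the next number does not fit in the current one; any two consecutive groups then have total sum greater than $1$. This observation has two consequences.

First, suppose that $x$ is a convex combination of vectors $x_0,\dots,x_n$ in an $r$-normed space, with coefficients $t_i$. Then $\sum t_i^r\le(n+1)^{1-r}$, and grouping the numbers $t_i^r$ gives
\begin{equation}
\label{2.3}
\lambda(x)\le\big(2(n+1)^{1-r}+1\big)\max_i\lambda(x_i).
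\end{equation}

Second, let $P\subset(0,1)$. We write the elements of $\ell_P$ as sequences $z=\{z_j\}$, where the $j$th coordinate belongs to the summand with exponent $p_j\in P$. Put
$$
\rho(z)\df\sum_j\f_j(|z_j|),\quad\text{where}\quad\f_j(t)=t+t^{p_j}.
$$
The function $\rho$ is subadditive, and
\begin{equation}
\label{2.4}
\frac{\rho(z)}{2\card P}\le\lambda(z)\le2\rho(z)+1.
\end{equation}
The left inequality holds because $\rho\le2\card P$ on the unit ball. For the right one, work in each summand separately: cut every coordinate with $|z_j|>1$ into $\lceil|z_j|\rceil$ equal pieces, and group the numbers $|z_j|^{p_j}$ for the other coordinates.

{\bf Two embedding theorems.} A map $f$ between Banach spaces is a {\it coarse Lipschitz embedding} if for some $C$
$$
C^{-1}\|x-y\|-C\le\|f(x)-f(y)\|\le C\|x-y\|+C\quad\text{for all }x,y.
$$
The following two results are used only in \S 6.

The theorem of Kalton and Randrianarivony [KR]: {\it if $P\subset[1,\infty)$ is finite, $1\le q<\infty$, and there is a coarse Lipschitz embedding of $\ell_q$ in $\ell_P$, then $q\in P$.}

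A special case of Assouad's theorem [As]: {\it for $0<p<1$ there are $k$, $C$ and a map $a_p:\R\to\R^k$ such that}
\begin{equation}
\label{2.5}
C^{-1}|s-t|^p\le\|a_p(s)-a_p(t)\|_1\le C|s-t|^p,\quad s,t\in\R.
\end{equation}

{\bf A deviation inequality.} Let $\xi$ be a finite sum of independent random variables with values in $[0,a]$. Since $e^t\le1+2t$ on $[0,1]$, we have $\E e^{\xi/a}\le\exp(2\E\xi/a)$. Hence
\begin{equation}
\label{2.6}
\mathbb P\{\xi\ge2\E\xi+as\}\le e^{-s},\quad s>0.
\end{equation}

\section{\bf Absorption of $\ell_1$}

In this section $0<p<1$, and $C$ denotes constants that depend only on $p$.

\begin{thm}
\label{t3.1}
Let $0<p<1$. Then $\ell_p\oplus\ell_1$ is uniformly homeomorphic to $\ell_p$.
\end{thm}

We deduce the theorem from a lemma which splits off one copy of the real line. What matters is that the line carries its usual metric, while $\ell_p$ carries the metric $d_p$. Put $\omega(t)=t+t^p$. Products of metric spaces are given the sum of the metrics.

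\begin{lem}
\label{t3.2}
There are a subset $K$ of $(\ell_p,d_p)$ containing $0$ and a bijection $\Psi:\R\times K\to\ell_p$ such that $\Psi(0,0)=0$ and both $\Psi$ and $\Psi^{-1}$ take points at distance $t$ to points at distance at most $C\omega(t)$.
\end{lem}

{\bf Proof of Theorem \ref{t3.1}.} For a metric space $M$ with a base point $0$, let $\Sigma M$ be the set of sequences $\{y_i\}_{i\ge1}$ in $M$ with $\sum2^{-i}\dist(y_i,0)<\infty$. We give it the metric $\sum2^{-i}\dist(y_i,y_i')$. By rescaling coordinates, $\Sigma\R$ is isometric to $\ell_1$, and $\Sigma(\ell_p,d_p)$ is isometric to $(\ell_p,d_p)$.

The function $\omega$ is concave, and so
$$
\sum_{i\ge1}2^{-i}\omega(t_i)\le\omega\Big(\sum_{i\ge1}2^{-i}t_i\Big).
$$
Therefore, if we apply $\Psi$ in every coordinate, we obtain a uniform homeomorphism of $\ell_1\times\Sigma K$ onto $\ell_p$. We finish as in Pe\l czy\'nski's decomposition method. Writing $\sim$ for uniform homeomorphism, we have
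$$
\ell_1\times\ell_p\sim\ell_1\times\ell_1\times\Sigma K\sim\ell_1\times\Sigma K\sim\ell_p.\quad\bl
$$

{\bf Proof of Lemma \ref{t3.2}.} Let $v(u)=\max\{1-u^2,0\}$, and let $\{\tau_\theta\}$ be the flow of the vector field $v$ on $\R$. It fixes the points outside $(-1,1)$. Since $v$ is $2$-Lipschitz, for $|\theta|\le1$ we have
\begin{equation}
\label{3.1}
|\tau_\theta u-\tau_\theta u'|\le e^2|u-u'|,\qquad e^{-2}v(u)\le v(\tau_\theta u)\le e^2v(u).
\end{equation}

Let $h$ be the continuous function on $\R$ with $h(0)=0$ whose derivative is $v^{p-1}$ on $(-1,1)$ and $0$ outside $[-1,1]$. Since $v(u)\ge1-|u|$,
\begin{equation}
\label{3.2}
|h(u)-h(u')|\le\frac2p\,|u-u'|^p.
\end{equation}
Moreover, $\frac{d}{d\theta}h(\tau_\theta u)=v(\tau_\theta u)^p$.

Let $-1\le\theta\le\theta'\le1$, and put $\Delta=h(\tau_{\theta'}u)-h(\tau_\theta u)$. By \eqref{3.1},
\begin{equation}
\label{3.3}
\Delta\ge e^{-2}(\theta'-\theta)v(u)^p,\qquad
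|\tau_{\theta'}u-\tau_\theta u|^p\le e^2(\theta'-\theta)^pv(u)^p.
\end{equation}
As $v\le1$, it follows that
\begin{equation}
\label{3.4}
|\tau_{\theta'}u-\tau_\theta u|^p\le
\left\{\begin{array}{ll}e^4\Delta^p,&0<\theta'-\theta<1,\\e^4\Delta,&\text{otherwise}.\end{array}\right.
\end{equation}

We now let the flow act on the coordinates of a vector one after another. For $t\in\R$ and $x\in\ell_p$ put
$$
\theta_j(t)=\sign t\cdot\min\big\{1,\max\{|t|-j+1,0\}\big\},\quad j\ge1,
$$
$$
T_tx=\{\tau_{\theta_j(t)}x_j\}_{j\ge1},\qquad H(x)=\sum_{j\ge1}h(x_j).
$$
The map $T_t$ changes only finitely many coordinates, and its inverse is $T_{-t}$. By \eqref{3.1} and \eqref{3.2},
\begin{equation}
\label{3.5}
d_p(T_tx,T_ty)\le Cd_p(x,y),\qquad|H(x)-H(y)|\le Cd_p(x,y).
\end{equation}

Each $\theta_j$ is nondecreasing, and for $t<t'$ there are at most two indices $j$ with $0<\theta_j(t')-\theta_j(t)<1$. Summing \eqref{3.4} over the coordinates, we get
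\begin{equation}
\label{3.6}
d_p(T_tx,T_{t'}x)\le C\omega\big(|H(T_tx)-H(T_{t'}x)|\big).
\end{equation}

The function $t\mapsto H(T_tx)$ is continuous. By \eqref{3.3} it tends to $\pm\infty$ as $t\to\pm\infty$, because $v(x_j)\to1$. Hence for every $s\in\R$ the curve $\{T_tx:~t\in\R\}$ contains a point at which $H=s$. By \eqref{3.6} this point is unique. We denote it by $S(s,x)$.

Suppose that $S(s,x)=T_tx$. By \eqref{3.5},
$$
|H(T_ty)-s'|\le Cd_p(x,y)+|s-s'|.
$$
We compare $T_tx$ with $T_ty$ by \eqref{3.5}, and $T_ty$ with $S(s',y)$ by \eqref{3.6}. This gives
\begin{equation}
\label{3.7}
d_p\big(S(s,x),S(s',y)\big)\le C\omega\big(|s-s'|+d_p(x,y)\big).
\end{equation}

Let $K=\{x\in\ell_p:~H(x)=0\}$, and let $\Psi$ be the restriction of $S$ to $\R\times K$. Then $\Psi(0,0)=0$. The relations $y=T_tx$ and $x=T_{-t}y$ are equivalent, so $\Psi$ is a bijection with inverse $y\mapsto(H(y),S(0,y))$. The required estimates follow from \eqref{3.5} and \eqref{3.7}. $\bl$

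\medskip

{\bf Remark.} The space $\ell_p$, $p<1$, contains no subspace isomorphic to $\ell_1$ [St]. The two spaces in Theorem \ref{t3.1} are therefore not isomorphic, and the uniqueness theorem of [JLS] has no analogue for $p<1$.

\section{\bf Some Results on Maps of Cubes}

In this section and the next one we fix $q\in(0,1)$. We regard the cube $\I^n=[0,1]^n$ as a subset of $\ell_q$ and write $d$ for $d_q$. For $x,y\in\I^n$ we have
\begin{equation}
\label{4.1}
\|x-y\|_1\le d(x,y)\le n,\qquad\lambda(x-y)\le2d(x,y)+1.
\end{equation}
When we call a map between subsets of finite-dimensional spaces {\it Lipschitz}, we refer to Euclidean metrics. The size of its Lipschitz constant will play no role.

We first show that a continuous map close to the identity has a large image. Brouwer's theorem is used here in the same spirit as in the Gorelik principle, see [G] and [JLS]. For $J\subset\{1,\dots,n\}$ let $\pi_J$ be the coordinate projection onto $\R^J$.

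\begin{lem}
\label{t4.1}
Let $0<\eta<1/3$ and $N=n-\lfloor3\eta n\rfloor$. Suppose that $U:\I^n\to\I^n$ is continuous and $\|U(x)-x\|_1\le\eta n$ for all $x$. Then there is a set $J$ with $\card J=N$ such that
$$
\vol_N\big(\pi_JU(\I^n)\big)\ge6^{-n}.
$$
\end{lem}

\Pf Let $\Pi:\R^n\to\I^n$ be the coordinatewise truncation, and let $y\in[1/3,2/3]^n$. The map $x\mapsto\Pi(x-U(x)+y)$ has a fixed point $x\in\I^n$. If $U_i(x)>y_i$, then $x_i=0$, and if $U_i(x)<y_i$, then $x_i=1$. In both cases $|U_i(x)-x_i|>1/3$. Hence $U_i(x)=y_i$ for at least $N$ indices $i$.

Thus the cube $[1/3,2/3]^n$, which has volume $3^{-n}$, is covered by the sets
$$
\{y\in\I^n:~\pi_Jy\in\pi_JU(\I^n)\},\quad\card J=N.
$$
There are at most $2^n$ of them, and their volumes are $\vol_N(\pi_JU(\I^n))$. $\bl$

\medskip

Next we replace coarse maps by continuous ones. The errors $o(n)$ below are uniform in all the points involved.

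\begin{lem}
\label{t4.2}
Let $P\subset(0,1)$, let $Y$ be an $r$-normed quasi-Banach space, and suppose that $\ell_q$ is a coarse retract of $E=\ell_P\oplus Y$. Then there is a constant $C$ with the following property. For every $n$ there are a finite-dimensional subspace $E_n=X_n\oplus Y_n$ of $E$, where $X_n$ is spanned by coordinate vectors, a Lipschitz map $F:\I^n\to E_n$ and a smooth map $G:E_n\to\I^n$ such that
\begin{align}
\label{4.2}
\lambda(F(x)-F(y))&\le Cd(x,y)+o(n),\\
\label{4.3}
d(G(z),G(z'))&\le C\lambda(z-z')+o(n),\\
\label{4.4}
d(G(F(x)),x)&=o(n).
\end{align}
\end{lem}

\Pf Let $f:\ell_q\to E$ and $g:E\to\ell_q$ be the maps in the definition of a coarse retract. Let $g_0(z)\in\I^n$ consist of the first $n$ coordinates of $g(z)$ truncated to $[0,1]$. Since $\|x\|_q^q\le\lambda(x)$ on $\ell_q$, inequality \eqref{2.1} and the definition of a coarse retract give
\begin{equation}
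\label{4.5}
d(g_0(z),g_0(z'))\le C\lambda(z-z'),\qquad d(g_0(f(x)),x)\le C,\quad x\in\I^n.
\end{equation}

Triangulate $\I^n$ by simplices of $d$-diameter at most $1$. At each vertex $v$ choose $F(v)$ so that $\|F(v)-f(v)\|\le1$ and the component of $F(v)$ in $\ell_P$ is finitely supported. Extend $F$ affinely to the simplices. Its range lies in a subspace $E_n$ of the required form.

The vector $F(x)-f(x)$ is a convex combination of $n+1$ vectors $F(v)-f(x)$ of bounded length. The space $E$ is $s$-normed for $s=\min\{r,\min P\}$. So by \eqref{2.3},
\begin{equation}
\label{4.6}
\lambda(F(x)-f(x))\le Cn^{1-s}.
\end{equation}

Take a smooth locally finite partition of unity $\{\chi_k\}$ on $E_n$ such that $\chi_k$ is supported in the ball of radius $1$ about a point $z_k$. Put $G=\sum_k\chi_k\,g_0(z_k)$. By \eqref{4.1} and \eqref{4.5}, $\|G(z)-g_0(z)\|_1\le C$. H\"older's inequality yields
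\begin{equation}
\label{4.7}
d(G(z),g_0(z))\le Cn^{1-q}.
\end{equation}
The lemma follows from \eqref{2.1}, \eqref{4.1} and \eqref{4.5}--\eqref{4.7}. $\bl$

\medskip

The following theorem is where exponents smaller than $q$ are dealt with. A map from the cube to $\ell_P$ is split into one term of low dimension and many terms that strongly contract large distances. The use of random thresholds to pass from covering numbers to dimension goes back to the comparison of mean dimension with metric mean dimension by Lindenstrauss and Weiss [LW].

\begin{thm}
\label{t4.3}
Let $P\subset(0,q)$ be finite and nonempty, let $p=\max P$, and let $p/q<\kappa<1$. For any $A\ge1$, $\e>0$ and any positive integer $L$ there is $\e'\in(0,\e]$ such that the following holds for every $n$.

Let $X$ be the span of finitely many coordinate vectors of $\ell_P$, and let $F:\I^n\to X$ be a Lipschitz map satisfying
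$$
\rho(F(x)-F(y))\le Ad(x,y)+\e'n,\quad x,y\in\I^n.
$$
Then $F=u+w_1+\dots+w_L$, where all terms are Lipschitz maps from $\I^n$ to $X$ and

{\rm(i)} $u(\I^n)$ is contained in a finite union of affine subspaces of dimension at most $\kappa n$;

{\rm(ii)} $\rho(w_l(x)-w_l(y))\le 6AL^{-1}d(x,y)+\e n$ for all $x,y\in\I^n$ and all $l$.
\end{thm}

\Pf A constant can be absorbed in $u$, so we assume that $F(0)=0$. Fix $\kappa'\in(p/q,\kappa)$ and put $\beta=\kappa-\kappa'$. Choose $M$ so that
\begin{equation}
\label{4.8}
M(\kappa'-p/q)>1+1/q.
\end{equation}
In particular, $M>2$. Let $0<\tau\le\min\{\e,1/16\}$ be a small number to be specified, and put
$$
\sigma=\tau^M,\qquad\e'=\tfrac12\beta\sigma^p\tau,\qquad b_j=\tau^{1/p_j}.
$$
In this proof $C$ denotes constants that depend only on $A$, $q$, $\kappa$ and $\kappa'$.

{\it A net.} Take a grid $\cN\subset\I^n$ with $\lceil(A/\e')^{1/q}\rceil$ points in each direction, so that every $x\in\I^n$ has a neighbor $x'\in\cN$ with $d(x,x')\le\e'n/A$. Then
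\begin{equation}
\label{4.9}
\card\cN\le\big(C\sigma^{-p/q}\tau^{-1/q}\big)^n,\qquad
\rho(F(x)-F(x'))\le\beta\sigma^p\tau n.
\end{equation}

{\it The decomposition.} For each coordinate $j$ of $X$ choose $\theta_j$ uniformly in $[1/4,3/4]$ and a label $l_j$ uniformly in $\{1,\dots,L\}$, all choices being independent. Put $\Theta_j=b_j(\theta_j+\Z)$. Let $\psi_j$ be the continuous piecewise linear function on $\R$ with $\psi_j(0)=0$ whose slope is $1/(2\sigma)$ within distance $\sigma b_j$ of $\Theta_j$ and $0$ elsewhere.

The function $\psi_j$ is nondecreasing and fixes the points of $b_j\Z$. Hence $|\psi_j(t)-t|\le b_j$ for all $t$, and
\begin{equation}
\label{4.10}
\psi_j(t)\in b_j\Z\quad\text{if}\quad\dist(t,\Theta_j)\ge\sigma b_j.
\end{equation}
A given point lies within $\sigma b_j$ of $\Theta_j$ with probability at most $4\sigma$. So the expected slope at any point is at most $2$, and
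\begin{equation}
\label{4.11}
\E|\psi_j(s)-\psi_j(t)|\le2|s-t|.
\end{equation}

Put $u(x)=\{\psi_j(F_j(x))\}_j$ and $W=F-u$. Let $w_l$ be obtained from $W$ by keeping the coordinates with label $l$ and replacing the others by $0$. These maps are Lipschitz, and $F=u+\sum_lw_l$. We show that for small $\tau$ each of (i) and (ii) holds with probability at least $3/4$.

{\it Property} (i). Call an index $j$ {\it critical} for a point $x'\in\cN$ if
$$
\dist(F_j(x'),\Theta_j)\le2\sigma b_j.
$$
This is possible only if $|F_j(x')|\ge b_j/8$, in which case $\f_j(|F_j(x')|)\ge\tau/8$. Since $\rho(F(x'))\le2An$, at most $16An/\tau$ indices can be critical. They are critical independently, each with probability at most $8\sigma$. Let $k=\lceil\kappa'n\rceil$. For small $\tau$ the probability that $x'$ has at least $k$ critical indices is at most
$$
\frac1{k!}\Big(\frac{128An\sigma}{\tau}\Big)^k\le\Big(\frac{C\sigma}{\tau}\Big)^{\kappa'n}.
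$$
By \eqref{4.9}, the probability that this happens for some $x'\in\cN$ is at most
$$
\big(C\sigma^{\kappa'-p/q}\tau^{-1-1/q}\big)^n.
$$
In view of \eqref{4.8}, this is at most $4^{-n}$ if $\tau$ is small.

Suppose that every point of $\cN$ has fewer than $k$ critical indices, and let $x\in\I^n$. An index $j$ with $|F_j(x)-F_j(x')|\ge\sigma b_j$ contributes at least $\sigma^{p_j}\tau\ge\sigma^p\tau$ to $\rho(F(x)-F(x'))$. By \eqref{4.9} there are at most $\beta n$ such indices. If $j$ is not one of them and is not critical for $x'$, then $u_j(x)\in b_j\Z$ by \eqref{4.10}. Thus $u_j(x)\in b_j\Z$ for all but at most $\kappa n$ indices $j$. As $u(\I^n)$ is a bounded subset of a finite-dimensional space, (i) follows.

{\it Property} (ii). Fix $x',y'\in\cN$ and a label $l$. Then $\rho(w_l(x')-w_l(y'))$ is the sum of the independent random variables
$$
\xi_j={\bf 1}_{\{l_j=l\}}\,\f_j\big(|W_j(x')-W_j(y')|\big).
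$$
We have $\xi_j\le\f_j(2b_j)\le4\tau$. By \eqref{4.11} and the concavity of $\f_j$,
$$
\E\xi_j\le\frac3L\,\f_j\big(|F_j(x')-F_j(y')|\big).
$$
It follows from \eqref{2.6} that with probability at least $3/4$
\begin{equation}
\label{4.12}
\rho(w_l(x')-w_l(y'))\le\frac6L\,\rho(F(x')-F(y'))+4\tau\log\big(4L(\card\cN)^2\big)
\end{equation}
for all $x',y'\in\cN$ and all $l$ simultaneously.

It remains to pass from the net to the cube. The function $t-\psi_j(t)$ is $\sigma^{-1}$-Lipschitz and has modulus at most $1$, and $\f_j(t)\le3t^{p_j}$ for $0\le t\le2$. Therefore, by \eqref{4.9},
$$
\rho(w_l(x)-w_l(x'))\le3\sigma^{-p}\rho(F(x)-F(x'))\le3\tau n.
$$
Also, $\rho(F(x')-F(y'))\le Ad(x,y)+3\tau n$. Hence \eqref{4.12} gives
$$
\rho(w_l(x)-w_l(y))\le\frac{6A}L\,d(x,y)+24\tau n+4\tau\log\big(4L(\card\cN)^2\big).
$$
By \eqref{4.9} and the equality $\sigma=\tau^M$, the last two terms are at most $C'n\tau\log(1/\tau)$, where $C'$ depends neither on $n$ nor on $\tau$. So (ii) holds if $\tau$ is small. None of the conditions imposed on $\tau$ involves $n$, $X$ or $F$. $\bl$

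\section{\bf Coarse Retracts}

We can now prove that an exponent $q<1$ cannot be produced from the other exponents.

\begin{thm}
\label{t5.1}
Let $0<q<r\le1$. Let $P$ be a finite nonempty subset of $(0,q)$, and let $Y$ be an $r$-normed quasi-Banach space. Then $\ell_q$ is not a coarse retract of $\ell_P\oplus Y$.
\end{thm}

The idea is to perturb the retraction so that, on each small cell of the cube, different terms of the decomposition in Theorem \ref{t4.3} depend on different coordinates. If almost all coordinates go to the term $u$, the image of the cell has low dimension. The images of the remaining cells have small total volume. The perturbation is an iterate of the standard cubical approximation of the diagonal used in algebraic topology (see [Se]).

\medskip

\Pf Assume the contrary, and take $F$ and $G$ from Lemma \ref{t4.2}. Write $F=(F',F'')$ with $F':\I^n\to X_n$ and $F'':\I^n\to Y_n$. By \eqref{2.4} and \eqref{4.2}, there is $A\ge1$ such that
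\begin{equation}
\label{5.1}
\rho(F'(x)-F'(y))+\lambda(F''(x)-F''(y))\le Ad(x,y)+o(n).
\end{equation}

Fix $\kappa$ with $q^{-1}\max P<\kappa<1$, and put $c=(1-\kappa)/2$. Choose $\eta\in(0,c/3)$ so small that
$$
\gamma\df c\Big(\frac1q-\frac1r\Big)-\frac{3\eta}q>0.
$$
Three positive integers $m$, $L$ and $n$ will be chosen at the end, in this order. The constants $C$ below depend on none of them, and $o(n)$ refers to $n\to\infty$ with $m$ and $L$ fixed.

For large $n$ we can apply Theorem \ref{t4.3} to $F'$ with $\e=L^{-2}$. We obtain a decomposition $F'=u+w_1+\dots+w_L$ in which $u$ has property (i) and
\begin{align}
\label{5.2}
\rho(w_l(x)-w_l(y))&\le\frac{6A}L\,d(x,y)+\frac n{L^2},\\
\label{5.3}
\rho(u(x)-u(y))&\le7Ad(x,y)+\frac{2n}L.
\end{align}
Here \eqref{5.3} follows from \eqref{5.2}, since $u=F'-\sum_lw_l$.

{\it The perturbed map.} Divide each interval $[k/m,(k+1)/m]$, $0\le k<m$, into $L+1$ equal closed intervals and number them $0,1,\dots,L$ from left to right. For $0\le l\le L$ define a continuous function $\alpha_l:[0,1]\to[0,1]$ as follows. On $[k/m,(k+1)/m]$ it equals $k/m$ to the left of the interval with number $l$, it equals $(k+1)/m$ to the right of that interval, and it is affine on that interval. We let $\alpha_l$ act on $\I^n$ coordinatewise. Then
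\begin{equation}
\label{5.4}
d(\alpha_lx,x)\le nm^{-q}.
\end{equation}

By a {\it cell} we mean a product of $n$ of the numbered intervals. Given a cell, let $k_l$ be the number of its factors that have number $l$, so that $k_0+\dots+k_L=n$. On this cell $\alpha_lx$ depends only on the corresponding $k_l$ coordinates of $x$. For $x$ and $y$ in the cell,
\begin{equation}
\label{5.5}
d(\alpha_lx,\alpha_ly)\le k_lm^{-q},\qquad
d(\alpha_lx,\alpha_{l+1}x)\le(k_l+k_{l+1})m^{-q}.
\end{equation}

Define $\Phi=(\Phi',\Phi''):\I^n\to E_n$ by
$$
\Phi'(x)=u(\alpha_0x)+\sum_{l=1}^Lw_l(\alpha_lx),\qquad
\Phi''(x)=\frac1L\sum_{l=1}^LF''(\alpha_lx).
$$
Then $U\df G\circ\Phi$ is a continuous map of $\I^n$ into itself.

{\it The map $U$ is close to the identity.} By \eqref{5.2}--\eqref{5.4},
$$
\rho(\Phi'(x)-F'(x))\le13Anm^{-q}+3n/L.
$$
For the second component we sum by parts:
$$
\Phi''(x)=F''(\alpha_1x)+\sum_{l=1}^{L-1}\Big(1-\frac lL\Big)\big(F''(\alpha_{l+1}x)-F''(\alpha_lx)\big).
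$$
By \eqref{5.1}, \eqref{5.4} and \eqref{5.5}, this implies
$$
\lambda(\Phi''(x)-F''(x))\le3Anm^{-q}+o(n).
$$
Using \eqref{2.4}, \eqref{4.3} and \eqref{4.4}, we conclude that
\begin{equation}
\label{5.6}
\|U(x)-x\|_1\le d(U(x),x)\le C_1n\big(m^{-q}+L^{-1}\big)+o(n),
\end{equation}
where $C_1$ does not depend on $m$, $L$ or $n$.

Now let $N=n-\lfloor3\eta n\rfloor$, and let $J$ be any set of $N$ indices. We estimate the volume of $\pi_JU(\I^n)$ by treating two kinds of cells separately.

{\it Cells with $k_0\ge(1-c)n$.} On such a cell $\Phi(x)=(u(\alpha_0x),0)+V(x)$, where $V$ is a Lipschitz map that depends on at most $cn$ coordinates. By property (i), the image of the cell under $\Phi$ is covered by finitely many Lipschitz images of cubes of dimension at most
$$
(\kappa+c)n=(1-c)n<N.
$$
The map $\pi_JG$ is smooth. Hence the image of the cell under $\pi_JU$ has zero $N$-dimensional volume.

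{\it Cells with $k_0<(1-c)n$.} Put $\delta=L^{-r}$ and $\nu=\lceil\delta^{-1/q}\rceil$. Note that $1/L\le\delta$. We cut each factor with number $0$ into $\nu$ equal parts. This divides the cell into $\nu^{k_0}$ boxes.

Let $x$ and $y$ lie in the same box. Then $d(\alpha_0x,\alpha_0y)\le\delta n$, and by \eqref{5.5}, $\sum_{l\ge1}d(\alpha_lx,\alpha_ly)\le n$. So \eqref{5.2} and \eqref{5.3} give
$$
\rho(\Phi'(x)-\Phi'(y))\le7A\delta n+(6A+3)n/L\le C\delta n,
$$
while \eqref{5.1} and \eqref{2.2} give
$$
\lambda(\Phi''(x)-\Phi''(y))\le2A\delta n+o(n).
$$
By \eqref{2.4} and \eqref{4.3}, for large $n$ the image of the box under $U$ has $d$-diameter at most $C\delta n$. The volume of its projection to $\R^J$ is therefore at most
$$
\vol_N\Big\{y:~\sum_i|y_i|^q\le C\delta n\Big\}
\le e^{Cn}\int_{\R^N}\exp\Big(-\frac1\delta\sum_i|y_i|^q\Big)dy
\le C^n\delta^{(1-3\eta)n/q}.
$$

There are $m^n\binom nkL^{n-k}$ cells with $k_0=k$. Since $L=\delta^{-1/r}$ and $\nu\le2\delta^{-1/q}$, the total number of boxes is
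$$
\sum_{k<(1-c)n}m^n\binom nkL^{n-k}\nu^k\le(4m)^n\,\delta^{-n/q+cn(1/q-1/r)}.
$$
Multiplying the last two estimates, we obtain for large $n$
\begin{equation}
\label{5.7}
\vol_N\big(\pi_JU(\I^n)\big)\le\big(C_2mL^{-r\gamma}\big)^n,
\end{equation}
where $C_2$ does not depend on $m$, $L$, $n$ or $J$.

{\it Choice of the parameters.} Take $m$ with $C_1m^{-q}\le\eta/3$. Then take $L$ so large that $C_1/L\le\eta/3$ and $C_2mL^{-r\gamma}<1/6$. For large $n$, inequality \eqref{5.6} shows that $U$ satisfies the hypotheses of Lemma \ref{t4.1}, and \eqref{5.7} contradicts its conclusion. $\bl$

\begin{cor}
\label{t5.2}
Let $0<q<1$, and let $P\subset(0,\infty)$ be finite and nonempty. If $\ell_q$ is a coarse retract of $\ell_P$, then $q\in P$.
\end{cor}

\Pf Suppose that $q\notin P$. Enlarging $P$, we may assume that it contains $q/2$ and $1$. Let $r$ be the least element of $P$ greater than $q$. Then $r\le1$, and $Y=\ell_{P\cap(q,\infty)}$ is $r$-normed. Since $\ell_P=\ell_{P\cap(0,q)}\oplus Y$, this contradicts Theorem \ref{t5.1}. $\bl$

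\section{\bf The Classification}

In this section $P$ and $Q$ are finite nonempty subsets of $(0,\infty)$, and $P^*$ is the set defined in \S 1. By Theorem \ref{t3.1},
\begin{equation}
\label{6.1}
\ell_P\quad\text{is uniformly homeomorphic to}\quad\ell_{P^*}.
\end{equation}

\begin{thm}
\label{t6.1}
The following statements are equivalent:

{\rm(i)} $\ell_Q$ is a uniform retract of $\ell_P$;

{\rm(ii)} $\ell_Q$ is a coarse retract of $\ell_P$;

{\rm(iii)} $Q\subset P^*$.
\end{thm}

\Pf If $Q\subset P^*$, then $\ell_Q$ is complemented in $\ell_{P^*}$, and (i) follows from \eqref{6.1}. Since uniformly continuous maps are coarse, (i) implies (ii).

Suppose that (ii) holds, and let $q\in Q$. Then $\ell_q$ is a coarse retract of $\ell_P$. If $q<1$, then $q\in P$ by Corollary \ref{t5.2}.

Let $q\ge1$, and let $f:\ell_q\to\ell_P$ and $g:\ell_P\to\ell_q$ be the corresponding maps. Applying \eqref{2.1} to both of them, we get
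\begin{equation}
\label{6.2}
C^{-1}\|x-y\|_q-C\le\lambda(f(x)-f(y))\le C\|x-y\|_q+C.
\end{equation}
For $p\in P\cap(0,1)$ take $a_p$ as in \eqref{2.5} with $a_p(0)=0$, and consider the map
\begin{equation}
\label{6.3}
\{z_j\}\mapsto\{(z_j,a_p(z_j))\}
\end{equation}
from $\ell_p$ to $\ell_1$ (such coordinatewise embeddings are used in [A] and [AB]). The distance between the images of $z$ and $z'$ is equivalent to $\rho(z-z')$.

Apply these maps to the summands of $\ell_P$ with $p<1$, and leave the other summands unchanged. A finite sum of copies of $\ell_1$ is isomorphic to $\ell_1$. So, by \eqref{2.4} and \eqref{6.2}, composition with $f$ gives a coarse Lipschitz embedding of $\ell_q$ in the Banach space $\ell_{P^*\cap[1,\infty)}$. By the theorem of Kalton and Randrianarivony, $q\in P^*$. $\bl$

\medskip

We arrive at the main result of the paper.

\begin{thm}
\label{t6.2}
The following statements are equivalent:

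{\rm(i)} $\ell_P$ and $\ell_Q$ are uniformly homeomorphic;

{\rm(ii)} $\ell_P$ and $\ell_Q$ are coarsely equivalent;

{\rm(iii)} $P^*=Q^*$.
\end{thm}

\Pf By \eqref{6.1}, (iii) implies (i), and a uniform homeomorphism is a coarse equivalence. If (ii) holds, then each of the two spaces is a coarse retract of the other. By Theorem \ref{t6.1}, $Q\subset P^*$ and $P\subset Q^*$. The operation $P\mapsto P^*$ is monotone and idempotent, and so $P^*=Q^*$. $\bl$

\begin{cor}
\label{t6.3}
Let $0<p<1$ and $0<q<\infty$. Then $\ell_p\oplus\ell_q$ is uniformly homeomorphic to $\ell_p$ if and only if $q=p$ or $q=1$.
\end{cor}

\Pf Apply Theorem \ref{t6.2} to the sets $\{p,q\}$ and $\{p\}$. $\bl$

\medskip

{\bf Remark.} Give each space $\ell_p$, $0<p\le1$, the metric $\lambda(x-y)$. For $p<1$ the map \eqref{6.3} embeds $\ell_p$ in $\ell_1$, and Theorem \ref{t3.1} together with \eqref{2.1} embeds $\ell_1$ in $\ell_p$. Both embeddings preserve distances up to multiplicative and additive constants. Thus all these spaces embed in one another at large scales, and retracts cannot be replaced by embeddings in Theorem \ref{t6.1}.

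\end{document}
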